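\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Uniqueness for the fractional Laplacian by sliding]{Uniqueness of positive solutions \\ for the fractional Laplacian by sliding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Frank, Lenzmann and Silvestre that ground states of
$$
\Ds Q + Q - Q^{\alpha+1} = 0 \quad \mbox{in } \R^N
$$
are nondegenerate and unique up to translation, for all $N \geq 1$, all $s \in (0,1)$ and all subcritical $\alpha>0$. We compare one solution with the dilates of another, using a maximum principle that comes from the subharmonicity of $|x|^{-N-2s}$. The proof needs no extension to a half-space, no oscillation theory, no continuation in $s$ and no information about the case $s=1$. It does not use the Morse index either, so both conclusions hold for all positive solutions in $H^s(\R^N)$.
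\end{abstract}

\maketitle

\section{Introduction and Overview of the Results}

This paper is about nonnegative solutions $Q \in H^s(\R^N)$ of
\begin{equation} \label{eq:Q}
\Ds Q + Q - Q^{\alpha+1} = 0 \quad \mbox{in } \R^N,
\end{equation}
where $N \geq 1$, $0<s<1$, and $\alpha>0$ is subcritical. Frank, Lenzmann and Silvestre \cite{FLS} call such a solution a ground state if its Morse index is one. Their main result \cite[Theorems 3 and 4]{FLS} says that ground states are nondegenerate and unique up to translation. We prove this by a direct comparison of two solutions. The hypothesis on the Morse index turns out to be unnecessary.

\subsection*{Sketch of Main Ideas}
Let $P$ and $Q$ be positive radial solutions of \eqref{eq:Q}. Everything follows from one claim: for each $t \in [0,1]$, the quotient
\begin{equation} \label{eq:quotient}
\frac{\int_{B_r} P(tx)^{\alpha+1}\, Q(x) \, dx}{\int_{B_r} P(tx)\, Q(x)^{\alpha+1} \, dx} \quad \mbox{is nondecreasing in $r$.}
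\end{equation}

\subsubsection*{Sliding}
The claim is clear for $t=0$, since $Q$ is decreasing. As $t$ grows, it can only break down if the graph of $Q$ becomes tangent to that of a multiple of $P(t\,\cdot)$ at some radius $R$. The difference $w$ of the two functions is then nonnegative outside $B_R$. Inside $B_R$ it may change sign, but its integral against any positive increasing radial function is nonnegative. This is enough for a maximum principle, because the spherical means of the kernel of $\Ds$ are such functions.

\subsubsection*{Uniqueness and Nondegeneracy}
For $t=1$, exchanging $P$ and $Q$ turns the quotient into its reciprocal. It is therefore constant, which forces $P=Q$. For nondegeneracy we take $P=Q$, differentiate \eqref{eq:quotient} at $t=1$, and slide once more, now along an element of the kernel. The same maximum principle applies.

\subsection*{Review of Known Results}

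\subsubsection*{Ground States}
For $s=1$, uniqueness is Kwong's theorem \cite{Kw}. For $s<1$, ground states were treated by Frank and Lenzmann \cite{FL} when $N=1$, by Fall and Valdinoci \cite{FV} when $s$ is close to $1$, and in general in \cite{FLS}. The proof in \cite{FLS} has three stages.
\begin{itemize}
\item A monotonicity formula for the extension of \cite{CS}, modeled on \cite{CaSi}, gives a uniqueness theorem for linear radial equations.
\item This theorem, nodal domain bounds in $\R^{N+1}_+$, and a deformation to $s=1$ show that second radial eigenfunctions change sign once. Nondegeneracy follows.
\item A second continuation in $s$, with uniform a priori bounds, reduces uniqueness to Kwong's theorem.
\end{itemize}
Fall and Weth \cite{FW2}, who work in a ball, replace the first stage by a rearrangement argument, but keep the extension and the deformation. Li and Song \cite{LS} treat other nonlinearities, using the oscillation theorem of \cite{FLS} and a continuation in other parameters. None of the three stages occurs below. In particular, the linear theorems of \cite{FLS} are neither used nor reproved here.

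\subsubsection*{Positive Solutions}
Whether every positive solution is a minimizer was posed as an open problem in \cite{Fr}. The answers known to us concern $N=1$. The case $\alpha=1$ is due to Amick and Toland \cite{AT} for $s=1/2$ and to Fall and Weth for $s>1/6$; see \cite{FW1} and the account in \cite{JZZ}. Closest in aim to the present paper is the work of Jiang, Zeng and Zhou \cite{JZZ}, which also avoids continuation. It rests on convexity along interpolations like that of \cite{DYY} and covers many nonlinearities. For pure powers it applies when $N=1$, in part of the range $s \geq 1/5$, $\alpha \leq 2s/(1-s)$.

\subsubsection*{Sources of the Method}
The continuity argument is the sliding method of Berestycki and Nirenberg \cite{BN}, with dilations in place of translations. Studying the ratio of two radial solutions through their Wronskian is a familiar device for ODEs; see, e.g., \cite{KT}. The monotonicity of the spherical means of $|x-y|^{-N-2s}$ was used in rearrangement arguments by Ferone and Volzone \cite{FeVo} and by Fall and Weth \cite{FW2}. Applying the linearized operator to $Q$ and $x \cdot \nabla Q$ is classical \cite{CGNT,FL}. Reflection arguments for the nonradial part of its kernel appear in \cite{FL,FW1,DIS}. What we believe to be new is the monotonicity \eqref{eq:quotient} and the maximum principle behind it, Proposition \ref{prop:max}.

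\subsection*{Plan of the Paper}
Section \ref{sec:results} states the theorems and Section \ref{sec:max} proves the maximum principle. Uniqueness and nondegeneracy are deduced in Sections \ref{sec:unique} and \ref{sec:nondeg}. The appendix proves the standard facts on symmetry and decay. Beyond textbook material we quote only two results, both stated in the appendix: the asymptotics of the fractional heat kernel and the interior Schauder estimates.

\subsection*{Notation and Conventions}
All functions are real-valued. We write $f(r)$ for the value of a radial function at $|x|=r$, and monotonicity always refers to $r$. If $f$ is smooth on $\R^N$, then $f(r)$ is a smooth even function of $r$. The open ball of radius $r$ about the origin is $B_r$, and $B_\infty = \R^N$. We set
$$
\ell(f) = \lim_{|x| \to \infty} |x|^{N+2s} f(x),
$$
and say that $\ell(f)$ exists if the limit exists and is finite. Finally,
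$$
X = \{ f \in C^\infty(\R^N) : \mbox{$f$ is radial and $\ell(f)$ exists} \} \subset L^1(\R^N) \cap L^\infty(\R^N).
$$

\section{Main Results} \label{sec:results}

Throughout, $N \geq 1$, $0<s<1$, and $0<\alpha<\alpha_*$, where $\alpha_* = 4s/(N-2s)$ if $2s<N$ and $\alpha_* = +\infty$ otherwise. A \emph{positive solution} is a weak solution $Q \in H^s(\R^N)$ of \eqref{eq:Q} with $Q \geq 0$ and $Q \not\equiv 0$. Its linearized operator is
$$
L_+ = \Ds + 1 - (\alpha+1) Q^\alpha, \quad \mbox{acting in $L^2(\R^N)$.}
$$
We begin with the basic properties of such solutions. They are essentially known (see \cite{FQT,FL,FLS}), and we prove them in Appendix \ref{app}.

\begin{prop} \label{prop:Q}
After a translation, every positive solution $Q$ has the following properties.
\begin{enumerate}
\item[(i)] $Q \in X$, $Q>0$, $\ell(Q)>0$, and $Q'(r)<0$ for $r>0$.
\item[(ii)] The derivatives $\partial_{x_i} Q$ lie in $\ker L_+$, and every radial element of $\ker L_+$ lies in $X$.
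\item[(iii)] The function $Z = -x \cdot \nabla Q$ lies in $X$, and $L_+ Z = 2s\,(Q - Q^{\alpha+1})$.
\end{enumerate}
\end{prop}

\begin{thm}[Uniqueness] \label{thm:unique}
Any two positive solutions of \eqref{eq:Q} are translates of each other.
\end{thm}

\begin{thm}[Nondegeneracy] \label{thm:nondeg}
For every positive solution $Q$ of \eqref{eq:Q},
$$
\ker L_+ = \mathrm{span}\, \{ \partial_{x_1} Q, \ldots, \partial_{x_N} Q \}.
$$
\end{thm}

\begin{remarks*}
1.) A ground state in the sense of \cite{FLS} is a positive solution for which $L_+$ has exactly one negative eigenvalue. Theorems \ref{thm:unique} and \ref{thm:nondeg} therefore contain \cite[Theorems 4 and 3]{FLS}, for the whole range of $N$, $s$ and $\alpha$.

2.) It is well known that the fractional Gagliardo--Nirenberg--Sobolev inequality has an optimizer which is a positive solution of Morse index one; see \cite[Section 3]{FLS}. By Theorem \ref{thm:unique}, every positive solution is such an optimizer, which answers the question in \cite{Fr}. This remark is not used below.
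\end{remarks*}

In Sections \ref{sec:max}--\ref{sec:nondeg}, we fix a positive solution $Q$, centered as in Proposition \ref{prop:Q}.

\section{A Maximum Principle for Averages} \label{sec:max}

\subsection{Preliminaries}
For bounded smooth $w$ we have, locally uniformly in $x$,
\begin{equation} \label{eq:pv}
\Ds w(x) = \lim_{\eps \to 0} \int_{|x-y|>\eps} K(x-y) \big( w(x)-w(y) \big) \, dy,
\end{equation}
where $K(x) = c_{N,s} |x|^{-N-2s}$ with $c_{N,s}>0$. Away from the origin,
$$
\Delta K = (N+2s)(2s+2)\, |x|^{-2} K > 0 .
$$
For $r \neq r'$, let $k(r,r')=k(r',r)$ be the mean of $K(x-y)$ over $|x|=r$ and $|y|=r'$. Spherical means of a subharmonic function increase with the radius. Hence
\begin{equation} \label{eq:k}
r \mapsto k(r,r') \ \mbox{ is positive and nondecreasing on $[0,r')$.}
\end{equation}
For $N=1$ this is just the convexity of $K$ on each half-line.

We also need some standard facts about the resolvent, proved in Appendix \ref{app}.

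\begin{lemma} \label{lem:G}
The operator $(\Ds+1)^{-1}$ is convolution with a positive, radial, strictly decreasing function $G$ such that $\int G = 1$ and $0<\ell(G)<\infty$. If $F$ is bounded and $\ell(F)$ exists, then
\begin{equation} \label{eq:tail}
\ell(G * F) = \ell(F) + \ell(G) \int_{\R^N} F .
\end{equation}
\end{lemma}

\subsection{The Fractional Laplacian at a Point of Contact}

\begin{lemma} \label{lem:contact}
Let $w$ be smooth, bounded and radial.
\begin{enumerate}
\item[(i)] Let $0<R<\infty$. Suppose that $w(R)=0$, that $w \geq 0$ outside $B_R$, and that
\begin{equation} \label{eq:inside}
\int_{B_R} F w \geq 0 \quad \mbox{for all radial nondecreasing $F \geq 0$ with $Fw \in L^1(B_R)$.}
\end{equation}
Then $\Ds w(R) \leq 0$ and
\begin{equation} \label{eq:flux}
\int_{B_R} \big( Q \Ds w - w \Ds Q \big) \geq \Ds w(R) \int_{B_R} Q .
\end{equation}
\item[(ii)] Suppose that $w \geq 0$, $w \not\equiv 0$, and $w(0)=w''(0)=0$. Then $\Ds w(0)<0$ and $(\Ds w)''(0)<0$.
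\end{enumerate}
\end{lemma}

\begin{proof}
(i) The sign of $w$ outside $B_R$ gives $w'(R) \geq 0$. Applying \eqref{eq:inside} to indicator functions of thin annuli $B_R \setminus B_r$ gives $w'(R) \leq 0$. Hence $|w(x)| \leq C \min\{1, (|x|-R)^2\}$, and the integrals below converge absolutely. By \eqref{eq:k} we may take $F = k(\cdot,R)$ in \eqref{eq:inside}, so that
$$
-\Ds w(R) = \int_{\R^N} k(|y|,R)\, w(y) \, dy \geq J := \int_{|y|>R} k(R,|y|)\, w(y) \, dy \geq 0 .
$$
Next we insert \eqref{eq:pv} into the left side of \eqref{eq:flux}. The resulting integrand $K(x-y)(w(x)Q(y)-Q(x)w(y))$ is antisymmetric, so $B_R \times B_R$ contributes nothing. What remains is
$$
\int_{|y|>R} Q(y) \int_{B_R} k(|x|,|y|)\, w(x) \, dx \, dy \; - \int_{B_R} Q(x) \int_{|y|>R} k(|x|,|y|)\, w(y) \, dy \, dx .
$$
The first inner integral is nonnegative by \eqref{eq:k} and \eqref{eq:inside}. The second is at most $J$ by \eqref{eq:k}. Since $-J \geq \Ds w(R)$, this proves \eqref{eq:flux}.

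(ii) Here $w = O(|x|^4)$ near the origin, and $\Ds w(0) = -\int K w < 0$. The second assertion follows from $\Delta K>0$ and the identity
$$
N \, (\Ds w)''(0) = \Delta \Ds w(0) = -\int_{\R^N} w \, \Delta K .
$$
By a radial cutoff, it suffices to check the last equality in two cases. If $w$ vanishes near the origin, we differentiate \eqref{eq:pv} under the integral sign. If $w$ has compact support, then $\Delta \Ds w(0) = \Ds \Delta w(0) = -\int K \Delta w$, and we apply Green's formula outside $B_\eps$. The boundary terms are $O(\eps^{2-2s})$.
\end{proof}

As a first consequence, we have
\begin{equation} \label{eq:Q2}
Q''(0)<0 .
\end{equation}
Otherwise $Q''(0)=0$, and part (ii) would apply to $w = Q(0)-Q$. But the second derivative of $\Ds w = Q - Q^{\alpha+1}$ would then vanish at the origin.

\subsection{Averages over Balls}
By a \emph{pair} $(h,\rho)$ we mean two smooth radial functions such that $\rho>0$, both $\rho$ and $h\rho$ are integrable, and $h$ has a limit $h(\infty) \in (-\infty,+\infty]$ at infinity. We put $\bar h(0)=h(0)$ and
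$$
\bar h(r) = \frac{\int_{B_r} h \rho}{\int_{B_r} \rho} \quad \mbox{for $0<r \leq \infty$.}
$$
Differentiation gives
\begin{equation} \label{eq:hbar}
\bar h'(r) = \big( h(r) - \bar h(r) \big) \, \frac{d}{dr} \log \int_{B_r} \rho ,
\end{equation}
so $\bar h'$ has the sign of $h - \bar h$. By Taylor's formula,
\begin{equation} \label{eq:taylor}
h(r) - \bar h(r) = \frac{h''(0)}{N+2}\, r^2 + O(r^4) \quad \mbox{as $r \to 0$.}
\end{equation}
Thus $D(r) = (1+r^{-2})(h(r)-\bar h(r))$ extends to a continuous map from $[0,\infty]$ to $(-\infty,+\infty]$. We define
$$
m(h,\rho) = \min_{0 \leq r \leq \infty} D(r) \in \R .
$$
By \eqref{eq:hbar}, $m(h,\rho) \geq 0$ if and only if $\bar h$ is nondecreasing.

\begin{lemma} \label{lem:cont}
Let $(h_t,\rho_t)$ be pairs, indexed by $t$ in an interval $I$ and jointly smooth in $(t,x)$. Suppose that $\rho_t$ and $|h_t| \rho_t$ are bounded by $CQ$, locally uniformly in $t$. Suppose also that $(t,r) \mapsto h_t(r)$ is continuous from $I \times [0,\infty]$ to $(-\infty,+\infty]$. Then $m(h_t,\rho_t)$ is continuous in $t$.
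\end{lemma}

\begin{proof}
The corresponding function $D_t(r)$ is continuous on $I \times (0,\infty]$ by dominated convergence. It is also jointly continuous at $r=0$, since \eqref{eq:taylor} holds locally uniformly in $t$. As $[0,\infty]$ is compact, the minimum over $r$ is continuous in $t$.
\end{proof}

\subsection{The Maximum Principle}
For $a,b>0$ let
$$
\Phi(a,b) = \alpha \int_0^1 \Big( \frac{\theta}{a} + \frac{1-\theta}{b} \Big)^{-\alpha-1} d\theta .
$$
This function is positive and increasing in each variable, and
\begin{equation} \label{eq:Phi}
\Phi(a,b)\,(a-b) = ab\,(a^\alpha - b^\alpha), \qquad \Phi(a,a) = \alpha a^{\alpha+1}.
\end{equation}
The proofs of both theorems lead to the same linear equation, which we single out in a definition.

\begin{definition} \label{def:adm}
A pair $(h,\rho)$ is \emph{admissible} if $h(\infty)$ is finite, $\rho \leq C Q^{\alpha+2}$, and the following holds for every value $c$ of $h$ on $[0,\infty]$. There are $u,w \in X$, with $u$ strictly decreasing and $\ell(u)>0$, and constants $\delta>0$ and $\gamma \in \R$, such that $(h-c)\rho$ is a positive constant multiple of $\Phi(u,Q)\,w$ and
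\begin{equation} \label{eq:w}
Q \Ds w - w \Ds Q = \Phi(u,Q)\, w + Q \, \big( \delta u + \gamma u^{\alpha+1} \big) .
\end{equation}
\end{definition}

\begin{prop} \label{prop:max}
If $(h,\rho)$ is admissible, then $m(h,\rho) \neq 0$.
\end{prop}

\begin{proof}
Suppose that $m(h,\rho)=0$, and let the minimum be attained at $R \in [0,\infty]$. Then $h \geq \bar h$, the function $\bar h$ is nondecreasing, and $h(R) = \bar h(R) =: c$. Take $u,w,\delta,\gamma$ for this value of $c$, and write
$$
\phi = \Phi(u,Q), \qquad g = \delta u + \gamma u^{\alpha+1} .
$$
The function $\phi$ is positive and decreasing. It is comparable to $Q^{\alpha+1}$, because $u$ is comparable to $Q$. In particular,
\begin{equation} \label{eq:wbound}
|w| \leq C\, |h-c| \, Q .
\end{equation}

For $r \geq R$ we have $h(r) \geq \bar h(r) \geq c$, so $w \geq 0$ outside $B_R$. For $r \leq R$ we have $\bar h(r) \leq c$, with equality at $r=R$. This means that
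\begin{equation} \label{eq:annuli}
\int_{B_R} \phi w = 0 \qquad \mbox{and} \qquad \int_{B_R \setminus B_r} \phi w \geq 0 \quad \mbox{for $0 \leq r \leq R$.}
\end{equation}
It follows that $w$ satisfies \eqref{eq:inside}. Indeed, $F/\phi$ is nonnegative and nondecreasing, so its superlevel sets in $B_R$ are annuli $B_R \setminus B_r$ up to null sets. By Fubini's theorem,
$$
\int_{B_R} F w = \int_0^\infty \Big( \int_{B_R \cap \{ F/\phi > \lambda \}} \phi w \Big) \, d\lambda \geq 0 .
$$
We now distinguish three cases.

\smallskip
\emph{Case $0<R<\infty$.} Since $w(R)=0$, equation \eqref{eq:w} and Lemma \ref{lem:contact} (i) give $g(R) = \Ds w(R) \leq 0$. Hence $\gamma<0$, and $-g = u\,(|\gamma| u^\alpha - \delta)$ is a product of two functions that are nonnegative and strictly decreasing on $[0,R]$. Thus $g<g(R)$ in $B_R$. We integrate \eqref{eq:w} over $B_R$ and use \eqref{eq:annuli} to obtain
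$$
\int_{B_R} \big( Q \Ds w - w \Ds Q \big) = \int_{B_R} Q g < g(R) \int_{B_R} Q = \Ds w(R) \int_{B_R} Q .
$$
This contradicts \eqref{eq:flux}.

\smallskip
\emph{Case $R=0$.} Here $w \geq 0$ everywhere, and $w \not\equiv 0$ by \eqref{eq:w}, since $g \not\equiv 0$. By \eqref{eq:taylor} we have $h''(0)=0$. Then \eqref{eq:wbound} gives $w = O(r^4)$, and \eqref{eq:w} gives $\Ds w = g + O(r^4)$ as $r \to 0$. By Lemma \ref{lem:contact} (ii), $g(0)<0$ and $g''(0)<0$. But $g(0)<0$ means that $\gamma u(0)^\alpha < -\delta$, and therefore
$$
g''(0) = \big( \delta + (\alpha+1) \gamma u(0)^\alpha \big)\, u''(0) \geq 0 ,
$$
a contradiction.

\smallskip
\emph{Case $R=\infty$.} Here $\ell(w)=0$ by \eqref{eq:wbound}, and $\int w \geq 0$ by \eqref{eq:inside}. By \eqref{eq:Q}, equation \eqref{eq:w} reads
$$
(\Ds+1)\, w = f, \qquad f = (Q^\alpha + \phi/Q)\, w + g .
$$
We have $\ell(f) = \delta \ell(u)>0$. Moreover $w = G*f$, so $\int f = \int w \geq 0$. Now \eqref{eq:tail} gives $\ell(w)>0$, a contradiction.
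\end{proof}

\section{Uniqueness of Positive Solutions} \label{sec:unique}

\subsection{Sliding by Dilations}
Let $P$ be a positive solution, also centered at the origin. For $0 \leq t \leq 1$ we set
$$
P_t(x) = P(tx), \qquad h_t = (P_t/Q)^\alpha, \qquad \rho_t = P_t\, Q^{\alpha+1} .
$$
Then $\bar h_t$ is the quotient in \eqref{eq:quotient}.

\begin{lemma} \label{lem:slide}
We have $m(h_t,\rho_t) \geq 0$ for all $t \in [0,1]$.
\end{lemma}

\begin{proof}
Both $\rho_t$ and $h_t \rho_t = P_t^{\alpha+1} Q$ are bounded by $CQ$. As $(t',r) \to (t,\infty)$ with $t>0$,
$$
P(t'r)/Q(r) \to t^{-N-2s}\, \ell(P)/\ell(Q) .
$$
Since $P(t'r)$ is nonincreasing in $t'$, it follows that the limit for $t=0$ is $+\infty$. By Lemma \ref{lem:cont}, the function $m(t) = m(h_t,\rho_t)$ is continuous on $[0,1]$.

The function $h_0 = (P(0)/Q)^\alpha$ increases strictly to $+\infty$, and $h_0''(0)>0$ by \eqref{eq:Q2}. Hence $m(0)>0$. By Proposition \ref{prop:max} and the intermediate value theorem, it remains to show that $(h_t,\rho_t)$ is admissible for $0<t<1$.

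For such $t$, the function $P_t$ is comparable to $Q$. So $\rho_t \leq C Q^{\alpha+2}$, and the values of $h_t$ on $[0,\infty]$ are finite and positive. Given $c>0$, we let $u = c^{-1/\alpha} P_t$ and $w = u-Q$. By \eqref{eq:Phi},
$$
(h_t - c)\rho_t = c^{1+1/\alpha}\, uQ\,(u^\alpha - Q^\alpha) = c^{1+1/\alpha}\, \Phi(u,Q)\, w .
$$
By scaling, $\Ds u = t^{2s} (c\,u^{\alpha+1} - u)$. Therefore
\begin{align*}
Q \Ds w - w \Ds Q &= Q \Ds u - u \Ds Q \\
&= uQ\,(u^\alpha - Q^\alpha) + Q \big( (1-t^{2s})\, u + (c\,t^{2s}-1)\, u^{\alpha+1} \big) .
\end{align*}
This is \eqref{eq:w} with $\delta = 1-t^{2s}>0$.
\end{proof}

\subsection{Completing the Proof of Theorem \ref{thm:unique}}
By Lemma \ref{lem:slide},
$$
\bar h_1(r) = \frac{\int_{B_r} P^{\alpha+1} Q}{\int_{B_r} P\, Q^{\alpha+1}}
$$
is nondecreasing. So is its reciprocal, as we see by exchanging $P$ and $Q$. Hence $\bar h_1$ is constant, and $h_1 = \bar h_1$ by \eqref{eq:hbar}. Thus $P = aQ$ for a constant $a>0$. Since both functions solve \eqref{eq:Q}, we have $a=1$. \hfill $\square$

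\section{Nondegeneracy of Positive Solutions} \label{sec:nondeg}

\subsection{The Radial Sector}

\begin{lemma} \label{lem:radial}
If $f \in \ker L_+$ is radial, then $f=0$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:Q}, both $f$ and $Z = -x \cdot \nabla Q$ belong to $X$. This time we consider the pairs
$$
h_t = (Z+tf)/Q, \qquad \rho = Q^{\alpha+2}, \qquad t \in \R .
$$
By Lemma \ref{lem:cont}, $m(t) = m(h_t,\rho)$ is continuous. Given $c \in \R$, we let $u=Q$ and $w = Z+tf-cQ$. Then $(h_t-c)\rho = \alpha^{-1} \Phi(Q,Q)\, w$. Since $L_+ Q = -\alpha Q^{\alpha+1}$, we also have
$$
L_+ w = 2s\, Q + (c\alpha - 2s)\, Q^{\alpha+1} .
$$
After multiplication by $Q$, this is \eqref{eq:w} with $\delta = 2s$. So all the pairs are admissible, and $m(t) \neq 0$ for every $t$.

Next we use Lemma \ref{lem:slide} with $P=Q$. For $0<\tau<1$, it shows that
$$
\frac{(Q(\tau x)/Q(x))^\alpha - 1}{\alpha\,(1-\tau)}
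$$
is, at $|x|=r$, at least as large as its average over $B_r$ with weight $Q(\tau x)\, Q(x)^{\alpha+1}$. As $\tau \to 1$, the function tends to $Z/Q$ and the weight tends to $\rho$, both locally uniformly. Hence $m(0) \geq 0$.

It follows that $m(t)>0$ for all $t \in \R$. For fixed $r>0$, the quantity $h_t(r) - \bar h_t(r)$ is thus a positive affine function of $t \in \R$, so its slope vanishes. In other words, $f/Q$ coincides with its own average for every $r$. By \eqref{eq:hbar}, $f$ is a constant multiple of $Q$. As $L_+ Q \neq 0$, we conclude that $f=0$.
\end{proof}

\subsection{The Nonradial Sector}
Let $H$ be an open half-space and $\sigma$ the reflection in $\partial H$. If $F \in L^2 + L^\infty$ satisfies $F \circ \sigma = -F$, then
\begin{equation} \label{eq:half}
(G*F)(x) = \int_H G_H(x,y) F(y) \, dy, \qquad G_H(x,y) = G(x-y) - G(x-\sigma y) .
\end{equation}
By Lemma \ref{lem:G}, the kernel $G_H$ is symmetric and $0<G_H(x,y) \leq G(x-y)$ for $x,y \in H$.

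\begin{lemma} \label{lem:nonradial}
If $f \in \ker L_+$ is orthogonal to $\partial_{x_1} Q, \ldots, \partial_{x_N} Q$, then $f$ is radial.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector and $H = \{ x \cdot e>0 \}$. The functions $v = f - f \circ \sigma$ and $\psi = -e \cdot \nabla Q$ lie in $\ker L_+$ and are odd under $\sigma$. Moreover, $\psi>0$ in $H$. Put $W = (\alpha+1) Q^\alpha$ and $TF(x) = \int_H G_H(x,y) W(y) F(y) \, dy$. By \eqref{eq:half}, we have $Tv=v$ and $T\psi=\psi$ in $H$.

If $v$ changed sign in $H$, then $|v|<T|v|$ almost everywhere in $H$. By the symmetry of $G_H$, this would give
$$
\int_H W \psi\, |v| < \int_H W \psi \; T|v| = \int_H W |v| \; T\psi = \int_H W \psi\, |v| ,
$$
which is absurd. So $v$ has one sign in $H$. Since $\int_H v \psi = \int_{\R^N} f \psi = 0$, we get $v=0$. Thus $f$ is invariant under all reflections that fix the origin, and these generate the orthogonal group.
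\end{proof}

\subsection{Completing the Proof of Theorem \ref{thm:nondeg}}
The functions $\partial_{x_i} Q$ lie in $\ker L_+$ by Proposition \ref{prop:Q}. An element of $\ker L_+$ orthogonal to all of them is radial by Lemma \ref{lem:nonradial}, and so it vanishes by Lemma \ref{lem:radial}. \hfill $\square$

\appendix

\section{Basic Properties of Positive Solutions} \label{app}

The arguments here are standard. The tail formula \eqref{eq:tail} is a variant of one in \cite[Appendix C]{FLS}, and the symmetry proof is the integral form of the moving plane method \cite{CLO,MZ}. We quote the following two results.

\begin{enumerate}
\item[(A)] \emph{Heat kernel.} The convolution kernel $p$ of $e^{-\Ds}$ is a bounded probability density. It is a mixture of centered Gaussians, hence positive, radial and strictly decreasing. The limit $\ell(p)$ exists and is positive \cite[Theorem 2.1]{BG}.

\item[(B)] \emph{Schauder estimates} (see \cite[Section 2]{Si} and \cite[Section 2]{RS}). If $v$ and $\Ds v$ are bounded, then $\|v\|_{C^\beta(\R^N)}<\infty$ for $0<\beta<2s$. Moreover, if $\beta>0$ and neither $\beta$ nor $\beta+2s$ is an integer, then
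$$
\|v\|_{C^{\beta+2s}(B_{1/2})} \leq C \big( \|v\|_{L^\infty(\R^N)} + \|v\|_{C^\beta(B_2)} + \|\Ds v\|_{C^\beta(B_2)} \big) .
$$
\end{enumerate}

\subsection{Proof of Lemma \ref{lem:G}}
The resolvent kernel is
$$
G(x) = \int_0^\infty e^{-t}\, t^{-N/(2s)}\, p(t^{-1/(2s)} x) \, dt .
$$
By (A), it is positive, radial and strictly decreasing, with integral one. Writing $z = t^{-1/(2s)} x$, we have $|x|^{N+2s} G(x) = \int_0^\infty t e^{-t} |z|^{N+2s} p(z) \, dt$. This is bounded, and it tends to $\ell(p)$ as $|x| \to \infty$. For later use, we note that Minkowski's inequality gives
\begin{equation} \label{eq:GLq}
G \in L^q(\R^N) \quad \mbox{if $1 \leq q \leq \infty$ and $1-1/q<2s/N$.}
\end{equation}
To prove \eqref{eq:tail}, we write $|x|^{N+2s} (G*F)(x)$ as
\begin{equation} \label{eq:split}
\int_{|y|<|x|/2} G(y)\, |x|^{N+2s} F(x-y) \, dy + \int_{|x-y| \geq |x|/2} |x|^{N+2s} G(x-y)\, F(y) \, dy .
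\end{equation}
The integrands are bounded by $CG(y)$ and $C|F(y)|$, respectively. By dominated convergence, the integrals tend to $\ell(F)$ and $\ell(G) \int F$. \hfill $\square$

\subsection{Decay for Linear Equations}

\begin{lemma} \label{lem:decay}
Let $v$, $V$ and $F$ be bounded functions with $v = G*(Vv+F)$. If $V \to 0$ at infinity and $\ell(F)$ exists, then $\ell(v)$ exists and equals $\ell(F) + \ell(G) \int (Vv+F)$.
\end{lemma}

\begin{proof}
Let $Y$ be the Banach space with norm $\|(1+|x|)^{N+2s} f\|_{L^\infty}$. Convolution with $G$ is bounded on $L^\infty$ and, by the splitting \eqref{eq:split}, on $Y$. For large $R$, the operator $Sf = G*(\mathbf{1}_{\{|x|>R\}} V f)$ therefore has norm less than one on both spaces. Since $v - Sv \in Y$, we get $v = \sum_{n \geq 0} S^n (v-Sv) \in Y$. Hence $\ell(Vv)=0$, and \eqref{eq:tail} applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Q}}
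Let $W = (\alpha+1) Q^\alpha$. We have $Q = G*Q^{\alpha+1}$, and $Q \in L^{\alpha+2}$ by Sobolev's inequality.

\subsubsection*{Step 1. Regularity}
The condition $\alpha<\alpha_*$ allows us to fix $\theta$ with $\alpha/(\alpha+2)<\theta<2s/N$. Suppose that $Q \in L^q$ for some $q \geq \alpha+2$. By \eqref{eq:GLq} and Young's inequality, $Q \in L^{\tilde q}$ with $1/\tilde q = \max\{0, (\alpha+1)/q - \theta\}$. Each such step either reaches $L^\infty$ or lowers $1/q$ by at least $\theta - \alpha/(\alpha+2)$. Hence $Q$ is bounded.

It follows that $Q = G*Q^{\alpha+1}$ is strictly positive and uniformly continuous. As $Q \in L^2$, it tends to zero at infinity. Now we apply (B) repeatedly, on balls with arbitrary centers. Since $z \mapsto z^{\alpha+1}$ is Lipschitz on $[0,\max Q]$, we find that $\nabla Q$ is bounded. Since this map is smooth on $(0,\infty)$, we find that $Q$ is smooth.

Any $f \in \ker L_+$ satisfies $f = G*(Wf)$ with $W$ bounded and smooth. The same two iterations show that $f$ is bounded and smooth.

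\subsubsection*{Step 2. Symmetry}
Fix a unit vector $e$. Let $H_\lambda = \{x \cdot e>\lambda\}$, let $\sigma_\lambda$ be the reflection in its boundary, and put
$$
d_\lambda = Q - Q \circ \sigma_\lambda, \qquad E_\lambda = \{ x \in H_\lambda : d_\lambda(x)>0 \} .
$$
For $x \in H_\lambda$, formula \eqref{eq:half} and convexity give
\begin{equation} \label{eq:planes}
\begin{aligned}
d_\lambda(x) &= \int_{H_\lambda} G_{H_\lambda}(x,y) \big( Q(y)^{\alpha+1} - Q(\sigma_\lambda y)^{\alpha+1} \big) \, dy \\
&\leq \int_{E_\lambda} G(x-y)\, W(y)\, d_\lambda(y) \, dy .
\end{aligned}
\end{equation}
Choose $R$ such that $W \leq 1/2$ outside $B_R$. Since $G$ is integrable with integral one, there is $\eps>0$ such that $|E_\lambda \cap B_R|<\eps$ implies $\int_{E_\lambda} G(x-y) W(y) \, dy \leq 3/4$ for all $x$. In that case $E_\lambda$ is empty, as we see by taking the supremum over $x \in E_\lambda$ in \eqref{eq:planes}.

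In particular, $E_\lambda$ is empty for $\lambda \geq R$. On the other hand, $0 \in E_\lambda$ for very negative $\lambda$. So $\mu = \sup\{\lambda : E_\lambda \neq \emptyset\}$ is finite, and $d_\mu \leq 0$ in $H_\mu$ by continuity. If $d_\mu \not\equiv 0$, the equality in \eqref{eq:planes} gives $d_\mu<0$ in $H_\mu$. Then $|E_\lambda \cap B_R| \to 0$ as $\lambda \to \mu$, so $E_\lambda$ is empty for all $\lambda$ near $\mu$. This contradicts the definition of $\mu$.

Hence $Q$ is symmetric about $\partial H_\mu$, and it is nonincreasing in the direction $e$ in $H_\mu$. For every $e$, this hyperplane contains the barycenter of the bounded open set $\{Q>\frac12 \max Q\}$. We take this point as the origin. Then $Q$ is radial and nonincreasing.

\subsubsection*{Step 3. Decay and Strict Monotonicity}
Lemma \ref{lem:decay} with $V = Q^\alpha$ and $F=0$ gives $\ell(Q) = \ell(G) \int Q^{\alpha+1}>0$. Differentiating $Q = G*Q^{\alpha+1}$, we get $\partial_{x_i} Q = G*(W \partial_{x_i} Q)$. In $\{x_1>0\}$ the function $\partial_{x_1} Q$ is nonpositive and not identically zero, so it is strictly negative there by \eqref{eq:half}. This proves (i).

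Lemma \ref{lem:decay} with $V=W$ and $F=0$ shows that $\ell(f)$ exists for every $f \in \ker L_+$. It also shows that $|\nabla Q| \leq C (1+|x|)^{-N-2s}$, so $\partial_{x_i} Q$ lies in $L^2$ and hence in $\ker L_+$. This proves (ii).

Finally, $Q_t(x) = Q(tx)$ satisfies
$$
Q_t = G * \big( t^{2s} Q_t^{\alpha+1} + (1-t^{2s})\, Q_t \big) .
$$
By the decay of $\nabla Q$, the derivative $\partial_t Q_t$ is bounded uniformly for $t$ near $1$. We may therefore differentiate at $t=1$, which gives $Z = G*\big(WZ + 2s\,(Q - Q^{\alpha+1})\big)$. One more application of Lemma \ref{lem:decay} proves (iii). \hfill $\square$

\end{document}
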